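\documentclass{amsart}
\usepackage{amsmath,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Tl}{\mathbb T}
\newcommand{\E}{\mathcal E_\ep}
\newcommand{\D}{\mathcal D_\ep}
\newcommand{\A}{\mathcal A}
\newcommand{\Q}{\mathcal Q}
\newcommand{\HH}{\mathcal H}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ud}{\,\mathrm d}

\title[Crystal plasticity from particle systems]{Crystal plasticity as a $\Gamma$-limit of frame-indifferent particle systems in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

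\begin{abstract}
We derive single-crystal perfect plasticity from a planar system of atoms that interact through a short-range pair potential and dissipate energy when they exchange neighbors. The model prescribes no slip systems, no Burgers vectors, no plastic strain and no separation between defects. Let $\ep$ be the lattice spacing and $\delta$ the yield strain. For $\ep|\log\ep|\ll\delta\ll(\ep/|\log\ep|)^{2/3}$, the incremental problems $\Gamma$-converge to those of Prandtl--Reuss plasticity with Schmid's yield criterion, and their solutions converge to a quasistatic evolution. For $\delta\gg\sqrt\ep$ this limit fails, because of kink bands.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

We prove that a frame-indifferent system of atoms in the plane, loaded through its boundary, flows on the macroscopic scale as a perfectly plastic single crystal.

The atomistic model has two ingredients. The first is the energy $\E(y)$ of a configuration $y$, given by a pair potential whose ground state is the triangular lattice with spacing $\ep$. Any two atoms interact when they are close, so that dislocations, vacancies, cavities and grain boundaries are all allowed. The second is the dissipation $\D(y,y')$ between two configurations. It measures the change of distance between atoms that are neighbors in $y$ or in $y'$, and the model case is the sum of the squares of these changes. Neither ingredient singles out any direction. We impose boundary displacements of order $\delta$ and, at each time step, we minimize
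\[
y'\longmapsto \E(y')+\kappa\delta\,\D(y,y'),
\]
where $y$ is the previous configuration and $\kappa>0$.

In the limit $\ep\to0$, the strain splits as $Eu=e+p$ into an elastic part and a trace-free plastic part. The stress $\sigma=\C e$ obeys \emph{Schmid's law}
\[
|s_k\cdot\sigma m_k|\le\kappa,\qquad k=1,2,3,
\]
where the $s_k$ are the close-packed directions and the $m_k$ are their normals. Moreover, $p$ evolves by slip on those systems for which equality holds. Compactness is proved in Theorem \ref{teo:comp}, $\Gamma$-convergence in Theorem \ref{teo:gamma}, and convergence to the quasistatic evolution in Theorem \ref{teo:evol}. Thus the slip systems, the yield surface, the incompressibility of plastic flow and the flow rule are all consequences of the atomistic model. The limit dissipation is $1$-homogeneous, although the atomistic one is superlinear, because slip is quantized.

Our starting point is the work of Alicandro, De Luca, Palombaro and Ponsiglione \cite{ADPP}, who compute the self-energy of finitely many well separated dislocations in a nonlinear lattice model. Their model has a reference lattice, and it needs an extra constraint to align the Burgers vectors with the deformed crystal. They raise two problems: how to separate elastic from plastic strain in a purely discrete nonlinear setting, and how to work directly on the deformed configuration, in the spirit of \cite{LM}. Here we work on the deformed configuration, and the decomposition of the strain is proved rather than assumed.

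The energy stored by dislocations has been analyzed in many other settings: semi-discrete \cite{GLP,Gi,MSZ,SZ}, discrete and linear \cite{ADLPP,CGO}, and at the scale of grain boundaries \cite{FGS,LL}. These results are static, and Burgers vectors are part of the data. Plastic flow has been derived from chains of bistable springs \cite{MT}, from the Frenkel--Kontorova model for parallel dislocations in one glide plane \cite{EIM}, and from models in which the dislocations and their dissipation are given \cite{BRT,MPS}. The kinematics of prescribed slips is studied in \cite{RSC}. For particles without a reference lattice, the available results include crystallization \cite{Th} and rigid polycrystals \cite{FKS}. We know of no earlier derivation of a multi-slip yield criterion and of its flow rule from a particle system.

The lower bound rests on two counting arguments. First, an atom in the bulk gains as many neighbors as it loses. Combined with a one-sided estimate, applied both forward and backward in time, this gives exactly Schmid's hexagon. Second, atoms are conserved, and this gives $\tr p=0$. Both arguments require the lattice to keep its orientation outside a set of area $o(\delta)$. This follows from a rigidity estimate in the spirit of \cite{MSZ}, which we prove directly and which allows for defects of any kind. For the upper bound we insert dislocation dipoles along atomic rows of the previous configuration, whose own defects are unknown.

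We work in the regime
\begin{equation}\label{regime}
\ep|\log\ep|\ll\delta\ll\big(\ep/|\log\ep|\big)^{2/3},
\end{equation}
in which the number of dislocations diverges. The first condition makes their self-energy negligible. Some upper bound on $\delta$ is necessary: in Proposition \ref{prop:kink} we show that, for $\delta\gg\sqrt\ep$, thin bands of rotated lattice dissipate less than Schmid's law predicts. This is a geometrically nonlinear effect. We leave open the window between the exponents $2/3$ and $1/2$. We also stress that the atomistic dissipation, which is related to the measure of rearrangement in \cite{FL}, is a constitutive assumption. Finally, as in \cite{ADGP}, we send $\ep$ to zero before the time step.

\vskip10pt
{\bf Notation:} For $k=1,2,3$ we set $s_k:=(\cos\frac{2\pi k}3,\sin\frac{2\pi k}3)$, and $m_k$ is the counterclockwise $\frac\pi2$-rotation of $s_k$. We set $S:=\{\pm s_1,\pm s_2,\pm s_3\}$, $\Tl:=\operatorname{span}_{\mathbb Z}S$ and $h:=\sqrt3/2$. Thus $h$ is both the distance between adjacent rows of $\Tl$ and the area per site. The symbols $\mathbb M$ and $\mathbb M_D$ denote the symmetric and the trace-free symmetric $2\times2$ matrices, $a\odot b$ is the symmetrized tensor product, and $Eu$ is the symmetrized gradient. We recall from \cite{Te} that $BD(\R^2)\subset L^2$, and that functions supported in a fixed ball with $|Eu|(\R^2)\le C$ form a precompact set in $L^1$. The positive constants $c,C$ do not depend on $\ep$, and $o(\cdot)$ refers to $\ep\to0$. We often omit the index $\ep$.

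\section{The incremental problem}

In this section we study a single time step. Except in Proposition \ref{prop:kink}, $\delta=\delta_\ep$ satisfies \eqref{regime}. We set
\[
\omega:=\delta^3|\log\ep|/\ep^2,\qquad\text{so that}\qquad\omega|\log\ep|\to0 .
\]

\subsection{Description of the problem}
Let $\Omega\subset\R^2$ be a bounded open set with Lipschitz boundary, and let $B$ be an open ball containing $\overline\Omega$.

\vskip5pt
\paragraph{\bf The configurations and the energy.}
A configuration is a map $y:\ep\Tl\to\R^2$, where $y_i$ is the position of the atom with label $i$. For $w\in C^2_c(B;\R^2)$ we set
\[
\A_\ep(w):=\{y:\ y_i=i+\delta w(i)\text{ if }i\notin\Omega,\ \ y_i\in\overline B\text{ if }i\in\Omega\}.
\]
The labels serve only to follow the atoms and to impose the boundary condition. The confinement to $\overline B$ makes $\A_\ep(w)$ compact.

Fix $\alpha\in(0,\alpha_0]$, where $\alpha_0$ is a small universal constant, and let $M_0$ be a large universal constant. Let $V\in C^0([0,\infty))$ be of class $C^2$ near $1$ and satisfy
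\[
V\ge M_0\text{ on }[0,1-\alpha],\qquad V=0\text{ on }[1+\alpha,\infty),\qquad V(r)>V(1)=-1\text{ for }r\ne1,\qquad V''(1)>0.
\]
Writing $r_{ij}:=|y_i-y_j|/\ep$, we define
\[
\E(y):=\ep^2\sum_i\Big(3+\frac12\sum_{j\ne i}V(r_{ij})\Big).
\]
Two distinct atoms are \emph{neighbors}, and form a \emph{bond}, if $r_{ij}<1+\alpha$.

\vskip5pt
\paragraph{\bf The dissipation.}
Let $t_0:=\sqrt3-1$, and let $\psi\in C^0([0,\infty);[0,\infty))$ satisfy
\begin{equation}\label{psi}
\psi(t)\le Ct^2\text{ for }t\le1,\qquad \lim_{t\to\infty}\frac{\psi(t)}t=\infty,\qquad \psi(t_0)=1,\qquad\psi(t)\ge1+\frac2h(t-t_0)\text{ for }t\ge t_0 .
\end{equation}
The model case is $\psi(t)=(t/t_0)^2$. One may also take $\psi=0$ near the origin, so that small elastic deformations dissipate nothing. A prime marks the quantities associated with a second configuration $y'$. We define
\[
\D(y,y'):=\frac{\ep^2}2\sum_{\{i,j\}\text{ bond of $y$ or of $y'$}}\psi(|r'_{ij}-r_{ij}|).
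\]
Both $\E$ and $\D$ are invariant under rigid motions of $y$ and of $y'$ separately, and under a common permutation of the labels.

\vskip5pt
\paragraph{\bf The elastic strain.}
A pair of atoms is \emph{close} if $r_{ij}<1-\alpha$, and an atom is \emph{crowded} if it belongs to a close pair. An atom is \emph{regular} if it is uncrowded and has six uncrowded neighbors; otherwise it is \emph{irregular}. Let $P(y)$ be the number of close pairs, and let $N(y)$ be $P(y)$ plus the number of irregular atoms. A \emph{triangle} of $y$ is the convex hull of three uncrowded atoms that are mutual neighbors. We denote by $G(y)$ the union of the triangles.

The following elementary facts hold for small $\alpha_0$ (compare \cite{Th}).
\begin{itemize}
\item[(G1)] Bonds between uncrowded atoms do not cross, and a triangle contains no atoms other than its vertices. Hence the triangles do not overlap.
\item[(G2)] Two uncrowded neighbors of an uncrowded atom subtend an angle of at least $\frac\pi3-C\alpha$, so there are at most six of them. If there are six, they lie within $C\alpha\ep$ of the vertices of a regular hexagon of side $\ep$. All the other atoms are then at distance at least $\frac32\ep$ from the center, since otherwise they would crowd the center or a vertex.
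\item[(G3)] By (G2), a bond between regular atoms is a side of two triangles. Hence $\partial G(y)$ consists of bonds with an irregular endpoint.
\end{itemize}
For a triangle $T$ with counterclockwise sides $\ep\xi_1,\ep\xi_2,\ep\xi_3$, we define $e_T\in\mathbb M$ by
\begin{equation}\label{defe}
\Id+2\delta e_T:=\frac23\sum_k\xi_k\otimes\xi_k .
\end{equation}
If $F_Ts_k=\xi_k$ for all $k$, the right-hand side equals $F_TF_T^{\mathrm T}$. Hence $F_T=(\Id+2\delta e_T)^{1/2}R_T$ for a rotation $R_T$, and
\begin{equation}\label{lengths}
|\xi_k|^2=1+2\delta\,R_Ts_k\cdot e_TR_Ts_k,\qquad |T|=\frac h2\ep^2\det(\Id+2\delta e_T)^{1/2}.
\end{equation}
In particular, $\delta|e_T|$ is comparable to $\max_k||\xi_k|-1|\le\alpha$. The \emph{elastic strain} $e^y$ equals $e_T$ on each triangle $T$ and vanishes outside $G(y)$. The \emph{displacement} $u^y$ equals $(y_i-i)/\delta$ on the Voronoi cell of $i$ in $\ep\Tl$.

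\vskip5pt
\paragraph{\bf The continuum model.}
Let $\A(w)$ be the set of the triples $(u,e,p)$ with $u\in BD(\R^2)$, $e\in L^2(\R^2;\mathbb M)$ and $p$ an $\mathbb M_D$-valued finite measure, such that
\[
Eu=e+p\ \text{ in }\R^2,\qquad u=w\ \text{ and }\ e=Ew\ \text{ a.e. outside }\Omega .
\]
The part of $p$ on $\partial\Omega$ describes slip at the boundary. We set
\[
\C e:=\tfrac{\sqrt3}4V''(1)\big((\tr e)\Id+2e\big),\qquad \Q(e):=\frac12\int_{\R^2}\C e:e\ud x,\qquad \HH(p):=\int_{\R^2}H\Big(\frac{\mathrm dp}{\mathrm d|p|}\Big)\ud|p|,
\]
where, for $q\in\mathbb M_D$,
\begin{equation}\label{defH}
H(q):=\min\Big\{\sum_k|\gamma_k|:\ q=\sum_k\gamma_k\,s_k\odot m_k\Big\}=\frac2h\max_k|m_k\cdot q\,m_k| .
\end{equation}
The two expressions agree because both have as unit ball the regular hexagon with vertices $\pm s_k\odot m_k$. Indeed, $|m_k\cdot(s_l\odot m_l)m_k|$ equals $0$ if $k=l$ and $h/2$ otherwise.

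\begin{definition}
We write $y_\ep\to(u,e)$ if $\E(y_\ep)\le C\delta^2$, $u^{y_\ep}\to u$ in $L^1$, and $e^{y_\ep}\rightharpoonup e$ in $L^2$. The convergence is \emph{strong} if, in addition, $\E(y_\ep)/\delta^2\to\Q(e)$.
\end{definition}

\subsection{Configurations with small energy}
The first lemma splits the energy into a core part and an elastic part. The latter is linearized as in \cite{BSV}.

\begin{lemma}\label{lem:energy}
Let $y=y_\ep\in\A_\ep(w)$.
\begin{itemize}
\item[(i)] For every set $X$ of labels and every $\rho\ge1$, we have $\#\{(i,j):i\in X,\ r_{ij}\le\rho\}\le C_\rho(\#X+P(y))$.
\item[(ii)] $\E(y)\ge c\,\ep^2N(y)+c\,\delta^2\|e^y\|_{L^2}^2$.
\item[(iii)] If $y_\ep\to(u,e)$, then $\liminf\E(y_\ep)/\delta^2\ge\Q(e)$. The convergence is strong if and only if $e^{y_\ep}\to e$ in $L^2$ and $N(y_\ep)=o(\delta^2/\ep^2)$. In that case, the number of bonds with $|r_{ij}-1|>\alpha/2$ is $o(\delta^2/\ep^2)$.
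\end{itemize}
\end{lemma}

\begin{proof}
Tile the plane with squares $Q$ of side $\ep/2$. Let $n_Q$ be the number of atoms in $Q$, let $x_Q\le n_Q$ be the number of those in $X$, and set $\nu_Q:=(n_Q-1)^+$. Two atoms in the same square are close, so $\sum_Q\nu_Q\le\sum_Q\nu_Q^2\le2P(y)$. Summing $x_Qn_{Q'}\le x_Q+\nu_{Q'}+\nu_Q\nu_{Q'}$ over the pairs of squares at distance at most $\rho\ep$, we obtain (i).

Let $n_i\le6$ be the number of uncrowded neighbors of an uncrowded atom $i$. Then
\[
\frac{\E(y)}{\ep^2}=\sum_{\text{bonds between uncrowded atoms}}\!\!\big(1+V(r_{ij})\big)+\frac12\sum_{i\text{ uncrowded}}(6-n_i)+3\,\#\{\text{crowded atoms}\}+\Sigma,
\]
where $\Sigma$ is the sum of $V(r_{ij})$ over the pairs containing a crowded atom. By (i), we have $(M_0-C_0)P(y)\le\Sigma\le CP(y)$ with $C_0$ universal, and we require $M_0\ge C_0+1$. In view of (G3),
\begin{equation}\label{split}
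c\,\ep^2N(y)\le\E(y)-\sum_T\mathcal E_T\le C\ep^2N(y),\qquad\text{where }\mathcal E_T:=\frac{\ep^2}2\sum_k\big(1+V(|\xi_k|)\big).
\end{equation}
We have $\sum_k(Rs_k\cdot eRs_k)^2=\frac38((\tr e)^2+2|e|^2)$ for every rotation $R$. Hence, by \eqref{lengths}, $\mathcal E_T$ is comparable to $\delta^2|T||e_T|^2$. Moreover, its ratio to $\frac12\delta^2|T|\,\C e_T:e_T$ tends to $1$ as $\delta|e_T|\to0$. This proves (ii).

For fixed $\eta>0$, the set $Z_\eta:=\{\delta|e^y|>\eta\}$ has vanishing area, so that $e^y\chi_{\R^2\setminus Z_\eta}\rightharpoonup e$. The lower bound in (iii) follows by lower semicontinuity, letting $\eta\to0$. By \eqref{split}, the energies converge if and only if $\ep^2N(y)/\delta^2\to0$, $\int_{Z_\eta}|e^y|^2\to0$ for every $\eta$, and $\Q(e^y)\to\Q(e)$. This is the stated characterization. Finally, $Z_\eta$ contains at most $C\delta^2\eta^{-2}\ep^{-2}\int_{Z_\eta}|e^y|^2$ triangles, which gives the last claim.
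\end{proof}

Next we measure the distance from the unrotated lattice. For a triangle $T$ let $\vartheta_T:=\max_k\dist(\xi_k,S)$. We set $\vartheta_i:=1$ if an irregular atom lies within $22\ep$ of $y_i$. Otherwise $B_{20\ep}(y_i)\subset G(y)$ by (G3), and we let $\vartheta_i$ be the maximum of $\vartheta_T$ over the triangles meeting this ball. By passing from each triangle to the adjacent ones, we find a universal $\eta_0\in(0,\frac1{10})$ with the following property.
\begin{itemize}
\item[(G4)] If $\vartheta_i\le\eta_0$, the atoms in $B_{15\ep}(y_i)$ lie within $C\vartheta_i\ep$ of distinct points of $y_i+\ep\Tl$, and every point of $(y_i+\ep\Tl)\cap B_{14\ep}(y_i)$ is so approximated.
\end{itemize}

\begin{lemma}\label{lem:rigid}
Let $y\in\A_\ep(w)$ satisfy $\E(y)\le C\delta^2$. Then the irregular atoms and the set $\R^2\setminus G(y)$ are covered by finitely many disjoint closed balls, with radii at least $2\ep$ and total radius at most $C\delta^2/\ep$. Moreover,
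\begin{equation}\label{rigid}
\ep^2\sum_i\vartheta_i^2\le C\delta\omega .
\end{equation}
\end{lemma}

\begin{proof}
Set $a:=\delta^2/\ep$, so that $\ep N(y)\le Ca$, $\ep\le\delta\le a\le1$, and $a^2|\log\ep|=\delta\omega$. By (G3), the balls of radius $2\ep$ centered at the irregular atoms cover $\partial G(y)$. We merge them into disjoint balls without increasing the total radius. The complement of these balls is connected, meets $G(y)$ and does not meet $\partial G(y)$. Hence it lies in $G(y)$.

To prove \eqref{rigid} we use complex notation, in which the $s_k$ are the cube roots of unity. On a triangle we have $\xi_k=\zeta s_k+O(\delta|e_T|)$ with $|\zeta|=1$. Since $s_k^6=1$ and $\sum_k\xi_k=\sum_ks_k=0$, Taylor's formula gives
\[
\sum_k\xi_k^{-5}=\zeta^{-5}\sum_ks_k-5\zeta^{-6}\sum_k(\xi_k-\zeta s_k)+O(\delta^2|e_T|^2)=O(\delta^2|e_T|^2).
\]
Therefore there is a real-linear map $A_T$ such that $A_T\xi=\xi^{-5}+O(\delta^2|e_T|^2)$ for all the six vectors $\xi=\pm\xi_k$. Writing $A_Tz=(1+g_1)z+g_2\bar z$, we have
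\[
g_1=\zeta^{-6}-1+O(\delta|e_T|),\qquad g_2=O(\delta|e_T|),\qquad \vartheta_T\le C\big(\min\{|g_1|,1\}+\delta|e_T|\big).
\]
Outside $G(y)$ we set $g_1:=-1$ and $g_2:=0$. The functions $g_1,g_2$ have compact support.

Consider the form $(1+g_1)\mathrm dz+g_2\mathrm d\bar z$. Its tangential jump across a common side of two triangles $T,\tilde T$ is $O(\delta^2|e_T|^2+\delta^2|e_{\tilde T}|^2)$, and its jump across $\partial G(y)$ is bounded. Hence $\mu:=\bar\partial g_1-\partial g_2$ is a measure, and
\[
|\mu|(\R^2)\le C\ep\sum_T\delta^2|e_T|^2+C\ep N(y)\le Ca .
\]
We obtain $g_1=\mathcal Sg_2+\frac1{\pi z}*\mu$, where the Beurling transform $\mathcal S$ is an isometry of $L^2$. The last term satisfies the weak-type estimate $|\{|\frac1{\pi z}*\mu|>t\}|\le Ca^2/t^2$. Since $\vartheta_T=0$ outside a fixed ball,
\[
\sum_T|T|\vartheta_T^2\le C\delta^2+C\int_0^1t\min\{1,a^2/t^2\}\ud t\le Ca^2|\log\ep|=C\delta\omega .
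\]
Finally, Lemma \ref{lem:energy}(i) gives $\sum_i\vartheta_i^2\le CN(y)+C\sum_T\vartheta_T^2$, and \eqref{rigid} follows.
\end{proof}

\subsection{Compactness}
In this subsection and in the next one we fix $w,w'\in C^2_c(B;\R^2)$, a triple $(u,e,p)\in\A(w)$, and configurations $y_\ep\in\A_\ep(w)$ with $y_\ep\to(u,e)$.

\begin{theorem}\label{teo:comp}
Let $y'_\ep\in\A_\ep(w')$ satisfy $\E(y'_\ep)+\delta\D(y_\ep,y'_\ep)\le C\delta^2$. Then, up to a subsequence, $y'_\ep\to(u',e')$ for some $(u',e',p')\in\A(w')$.
\end{theorem}

\begin{proof}
We call \emph{negligible} a set of area $o(\delta)$, or a set of $o(\delta/\ep^2)$ labels. By Lemma \ref{lem:energy}(ii), we may assume that $e^{y'}\rightharpoonup e'$ in $L^2$.

\emph{Step 1: interpolation.} Let $f:G(y)\to\R^2$ be affine on each triangle, with $f(y_i)=y'_i$ at the vertices. On a triangle $T$ we have $|\nabla f|\le C(1+t_T)$, where $t_T$ is the largest value of $|r'_{ij}-r_{ij}|$ over the sides. Also, $\sum_T|T|\psi(t_T)\le C\delta$. Hence, for $A\subset G(y)$ and $\Lambda$ large,
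\[
\int_A|\nabla f|\le C\Lambda|A|+C\delta\sup_{t\ge\Lambda}\frac t{\psi(t)} .
\]
By \eqref{psi}, it follows that
\begin{equation}\label{equi}
\int_A|\nabla f|=o(\delta)\qquad\text{whenever $A\subset G(y)$ is negligible.}
\end{equation}

We apply the ball construction \cite[Theorem 4.2]{SS} to the balls of Lemma \ref{lem:rigid}. It gives families $\mathcal B_t$, $t\in[0,1]$, of disjoint closed balls. Their unions $\Omega_t$ increase, and their total radius is $\exp(t)$ times the initial one. Except at finitely many merging times, each ball dilates about its center at unit exponential rate. In polar coordinates we get
\[
\int_0^1\sum_{B_r(x)\in\mathcal B_t}r\int_{\partial B_r(x)}|\nabla f|\ud s\ud t\le\int_{\Omega_1\setminus \Omega_0}|\nabla f|=o(\delta),
\]
because $|\Omega_1|\le C\delta^4/\ep^2=o(\delta)$. We fix $t$ for which the integrand is $o(\delta)$. We let $\tilde f:=f$ outside $\Omega_t$. In each ball of $\mathcal B_t$, we let $\tilde f$ be affine along the radii, equal to $f$ on the boundary, and equal at the center to the mean of $f$ on the boundary. Then $\int_{\Omega_t}|\nabla\tilde f|=o(\delta)$. The function
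\[
v_\ep(x):=(\tilde f(x)-x)/\delta
\]
is Lipschitz and is supported in a fixed ball.

\emph{Step 2: one-sided estimates.} Let $\eta:=\omega^{1/4}$. We say that a label is \emph{good} if $\vartheta_i\le\eta$ and $\vartheta'_i\le\eta$. By \eqref{rigid}, the remaining labels are negligible. A triangle of $y$ with good vertices is \emph{intact} if its sides are bonds of $y'$, and \emph{broken} otherwise. The remaining triangles cover a negligible set. Fix $k$ and set $n:=m_k$.

If $T$ is intact, then $T':=f(T)$ is a triangle of $y'$. By \eqref{defe}, we have $\nabla f=(\Id+2\delta e_{T'})^{1/2}O(\Id+2\delta e_T)^{-1/2}$ for some orthogonal matrix $O$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{intact}
n\cdot\nabla f\,n-1\le\delta\,n\cdot(e_{T'}-e_T)n+C\delta^2(|e_T|^2+|e_{T'}|^2).
\end{equation}

Let $T$ be broken. One of its sides is almost parallel to $s_k$. Let $\ep\xi,\ep\tilde\xi$ be the other two sides, oriented towards their common vertex, and let $\ep\xi',\ep\tilde\xi'$ be their images under $\nabla f$. Since $\xi+\tilde\xi=\pm2hn+O(\eta)$, we have
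\[
n\cdot\nabla f\,n\le\frac{|n\cdot\xi'|+|n\cdot\tilde\xi'|}{2h}+C\eta|\nabla f| .
\]
If a side is still a bond in $y'$, its image lies within $\eta$ of $S$, so $|n\cdot\xi'|\le h+\eta$. If the side $\{i,j\}$ is \emph{lost}, that is, it is not a bond of $y'$, we use $|n\cdot\xi'|\le r'_{ij}$. In this case $r'_{ij}\ge\sqrt3-C\eta$ by (G4), so $r'_{ij}/h-1\ge1-C\eta$. At least one side is lost, and therefore
\begin{equation}\label{broken}
n\cdot\nabla f\,n-1\le\Big(\frac12+C\eta\Big)\sum_{\text{lost sides of }T}\Big(\frac{r'_{ij}}h-1\Big).
\end{equation}

For a good label $i$, let $J_i^-$ be the set of the neighbors that $i$ loses, and $J_i^+$ the set of those that it gains. We define
\[
d_i:=\sum_{j\in J_i^-\cup J_i^+}\psi(|r'_{ij}-r_{ij}|),\qquad\text{so that}\qquad\frac{\ep^2}4\sum_{i\text{ good}}d_i\le\D(y,y').
\]
By (G4) and \eqref{psi}, each term of $d_i$ is at least $1-o(1)$. Moreover, for $j\in J_i^-$,
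\[
\frac{r'_{ij}}h-1\le\frac12\psi(|r'_{ij}-r_{ij}|)+\frac12+o(1).
\]
The atom $i$ has six neighbors in both configurations, so $\#J_i^-=\#J_i^+$. The terms $\frac12$ can thus be charged to the gained neighbors, which gives
\begin{equation}\label{charge}
\sum_{j\in J_i^-}\Big(\frac{r'_{ij}}h-1\Big)\le\Big(\frac12+o(1)\Big)d_i .
\end{equation}
Each bond has two endpoints and lies in at most two triangles, and broken triangles have area $(\frac h2+o(1))\ep^2$. We combine \eqref{intact}--\eqref{charge}, and use \eqref{equi} and Step 1 on the negligible sets. For every nonnegative $\varphi\in C_c^1(\R^2)$ we obtain
\begin{equation}\label{onesided}
\int\varphi\;n\cdot Ev_\ep\,n\le\sum_{T\text{ intact}}\int_T\varphi\;n\cdot(e_{T'}-e_T)n+\frac h2\,\frac{\ep^2}{4\delta}\sum_{i\text{ good}}d_i\varphi(y_i)+o(1).
\end{equation}

\emph{Step 3: convergence of the displacements.} The same pointwise estimates show that the positive part of $m_k\cdot Ev_\ep m_k$ is bounded in $L^1$. So is the negative part, since this function has zero integral. The three quantities $m_k\cdot Am_k$ determine $A\in\mathbb M$, so $Ev_\ep$ is bounded in $L^1$. Up to a subsequence, $v_\ep\to v$ in $L^1$ with $v\in BD(\R^2)$.

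Let $g\in C^1_c(\R^2;\R^2)$. On a triangle $T$ disjoint from $\Omega_t$ the function $v_\ep$ is affine. Hence, at its vertices,
\[
\ep^2\Big|\frac{y'_i-y_i}\delta-g(y_i)\Big|\le C\int_T\big(|v_\ep-g|+\ep\|\nabla g\|_{L^\infty(T)}\big).
\]
The atoms that are not vertices of such a triangle lie within $2\ep$ of $\Omega_t$. Their labels are negligible, and $|y_i'-y_i|\le C$ for all $i$. Since also $|g(y_i)-g(i)|\le\|\nabla g\|_\infty|y_i-i|$, we get
\[
\limsup_{\ep\to0}\|u^{y'}-u^y-g\|_{L^1}\le C\|v-g\|_{L^1}.
\]
Letting $g\to v$, we conclude that $u^{y'}\to u':=u+v$ in $L^1$.

In particular, $u^y$ and $u^{y'}$ are equi-integrable. Hence there are numbers $\eta'=\eta'_\ep\to0$ such that
\begin{equation}\label{far}
\text{the labels with }|y_i-i|+|y'_i-i|>\eta'\text{ are negligible.}
\end{equation}
Clearly $u'=w'$ outside $\Omega$. By \eqref{far}, on compact subsets of $\R^2\setminus\overline\Omega$ all the triangles of $y'$, up to a negligible set, have their labels outside $\Omega$. On these triangles $e^{y'}=Ew'+o(1)$. Hence $e'=Ew'$ outside $\Omega$.

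\emph{Step 4: incompressibility.} Let $\varphi\in C^1_c(\R^2)$. We evaluate $h\ep^2\sum_i\varphi(y_i')$ in two ways. In either configuration, all but $O(\delta^2/\ep^2)$ atoms are vertices of exactly six triangles. Moreover, by \eqref{lengths},
\[
\frac h2\ep^2=|T|\big(1-\delta\tr e_T+O(\delta^2|e_T|^2)\big).
\]
We share each term of the sum equally among the six adjacent triangles, first of $y'$ and then of $y$. This gives
\[
\int\varphi\,(1-\delta\tr e^{y'})+o(\delta)=h\ep^2\sum_i\varphi(y'_i)=\int\varphi(\tilde f)\,(1-\delta\tr e^y)+o(\delta).
\]
Here we have used that $\Omega_t$ and the complements of $G(y)$ and $G(y')$ are negligible. We have also used that the quadrature errors are $O(\ep)=o(\delta)$, because $\nabla f$ is locally bounded in $L^1$.

Since $v_\ep\to v$ in $L^1$, we have $(\varphi(\tilde f)-\varphi)/\delta\to\nabla\varphi\cdot v$ in $L^1$. Dividing by $\delta$, we find $\int\nabla\varphi\cdot v=\int\varphi\tr(e-e')$, that is, $\operatorname{div}v=\tr(e'-e)$. Hence $p':=p+Ev-(e'-e)$ is trace-free, and $(u',e',p')\in\A(w')$.
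\end{proof}

\subsection{$\Gamma$-convergence}
We now identify the limit of the incremental functionals.

\begin{theorem}\label{teo:gamma}
Let $(u',e',p')\in\A(w')$.
\begin{itemize}
\item[(i)] ($\Gamma$-liminf inequality) If $y'_\ep\in\A_\ep(w')$ and $y'_\ep\to(u',e')$, then
\[
\Q(e')\le\liminf_{\ep\to0}\frac{\E(y'_\ep)}{\delta^2},\qquad\HH(p'-p)\le\liminf_{\ep\to0}\frac{\D(y_\ep,y'_\ep)}\delta .
\]
\item[(ii)] ($\Gamma$-limsup inequality) If $y_\ep\to(u,e)$ strongly, then there exist $y'_\ep\in\A_\ep(w')$ such that $y'_\ep\to(u',e')$ strongly and $\D(y_\ep,y'_\ep)/\delta\to\HH(p'-p)$.
\end{itemize}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{teo:gamma}(i)]
The first inequality is in Lemma \ref{lem:energy}(iii). For the second one, we may assume that the liminf is a finite limit, and we use the notation of the previous proof. We remove from the good labels those in \eqref{far}. As they are negligible, \eqref{onesided} still holds. Up to a subsequence, the measures with mass $\ep^2d_i/(4\delta)$ at each good label $i$ converge weakly$^*$ to a measure $\lambda$, and $\lambda(\R^2)\le\lim\D(y,y')/\delta$.

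There are $O(\delta/\ep^2)$ broken triangles. So the intact triangles cover the plane up to a set of vanishing area, and by symmetry so do their images $T'$. These images are distinct, lie at distance $o(1)$ from $T$, and satisfy $|T'|=(1+o(1))|T|$. We can therefore pass to the limit in \eqref{onesided}. With $q:=p'-p=Ev-(e'-e)$, we obtain
\[
m_k\cdot q\,m_k\le\frac h2\lambda\qquad\text{as measures, for }k=1,2,3.
\]
Now we exchange the roles of $y$ and $y'$. The good labels and the numbers $d_i$ do not change, so neither does $\lambda$, whereas $q$ changes sign. Hence $|m_k\cdot q\,m_k|\le\frac h2\lambda$ for every $k$. It follows that $q\ll\lambda$ and, by \eqref{defH}, that $H(\mathrm dq/\mathrm d\lambda)\le1$. Thus $\HH(q)\le\lambda(\R^2)$.
\end{proof}

The recovery sequence requires the following density result.

\begin{lemma}\label{lem:density}
Let $(v,\hat e,q)\in\A(\hat w)$, with $\hat w\in C^2_c(B;\R^2)$. Then there exist $v_n\in\hat w+C^\infty_c(\Omega;\R^2)$ and $q_n$ such that
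\[
v_n\to v\text{ in }L^1,\qquad Ev_n-q_n\to\hat e\text{ in }L^2,\qquad\limsup_n\HH(q_n)\le\HH(q).
\]
Each $q_n$ is a finite sum of terms $\gamma\,b\odot\nu\,\chi_\Pi$, where $\gamma>0$, $b\in S$, $\nu$ is a unit vector orthogonal to $b$, and the sets $\Pi\subset\Omega$ are disjoint closed squares with sides parallel to $b$ and $\nu$.
\end{lemma}

\begin{proof}
Let $z:=v-\hat w$. Then $z\in L^2$, $Ez-q\in L^2$, and $z$ and $q$ are supported in $\overline\Omega$. As $\partial\Omega$ is Lipschitz, there are a finite partition of unity $\{\varphi_j\}$ near $\overline\Omega$ and shifted mollifiers $\rho_n^j$ such that $z_n:=\sum_j(\varphi_jz)*\rho^j_n$ and $q_n:=\sum_j(\varphi_jq)*\rho^j_n$ have compact support in $\Omega$. We have $z_n\to z$ in $L^1$, $\HH(q_n)\le\HH(q)$ and
\[
Ez_n-q_n=\sum_j\big(\varphi_j(Ez-q)+\nabla\varphi_j\odot z\big)*\rho_n^j\to Ez-q\quad\text{in }L^2.
\]
Since small changes of $q$ in $L^2$ are allowed, we may thus assume that $z$ is smooth, and that $q$ is constant on finitely many disjoint squares and vanishes elsewhere.

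On one of these squares, write $q=H(q)(\theta q^1+(1-\theta)q^2)$, where $\theta\in[0,1]$ and $q^1,q^2$ are vertices of the hexagon $\{H\le1\}$. As $q^1-q^2$ is trace-free, it equals $a\odot\nu$ for some vectors $a,\nu$. Let $\Phi$ be $1$-periodic, with $\Phi'=1-\theta$ on $(0,\theta)$ and $\Phi'=-\theta$ on $(\theta,1)$. Let $\zeta$ be a cut-off function for the square. We add $\frac1nH(q)\zeta(x)\Phi(n\nu\cdot x)a$ to $v$, and we add $H(q)\Phi'(n\nu\cdot x)a\odot\nu$ to $q$ in the square.

The new $q$ takes only the values $H(q)q^1$ and $H(q)q^2$, so $\HH(q)$ is unchanged. The changes of $v$ in $L^1$ and of $Ev-q$ in $L^2$ are small if $\zeta$ is close to $1$ in measure and $n$ is large. Finally, we mollify the added field, and we restrict $q$ to finitely many suitably oriented squares that almost fill the stripes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo:gamma}(ii)]
Let $v:=u'-u$ and $q:=p'-p$. By part (i), Lemma \ref{lem:density} and a diagonal argument, we may assume that $v$ and $q$ have the form of $v_n$ and $q_n$, with $\hat w=w'-w$. We describe the construction in one of the squares $\Pi$, where $q=\gamma\,b\odot\nu$. By \eqref{regime} we can choose $M=M_\ep$ such that
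\[
|\log\ep|\ll M\le|\log\ep|^2,\qquad M\omega\to0,\qquad\ell:=M\ep/\delta\to0 .
\]
We fill $\Pi$, up to a set of vanishing area, with disjoint boxes of length $\ell$ in direction $b$ and height $d:=\ep/(\gamma\delta)$ in direction $\nu$. There are at most $C\delta^2/(M\ep^2)$ boxes. In each box we use centered coordinates $x_1,x_2$ along $b,\nu$.

\emph{Step 1: choice of the rows.} If $\vartheta_i\le\eta_0$, let $i^\pm$ be the neighbor of $i$ with $|y_{i^\pm}-y_i\mp\ep b|\le\vartheta_i\ep$. Both maps $i\mapsto i^\pm$ are injective. Starting from any label $i$, we iterate each of them $\lceil\ell/\ep\rceil$ times, and we stop earlier if we reach a label $j$ with $\vartheta_j>\eta_0$. Let $\Sigma(i)$ be the sum of $\vartheta_j^2$ over all the labels visited, including $i$. By injectivity, each label is visited from at most $C\ell/\ep$ starting points. By \eqref{rigid},
\[
\ep^2\sum_i\Sigma(i)\le C\frac\ell\ep\,\delta\omega=CM\omega .
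\]
Let $\varsigma:=(M\omega)^{1/2}$. The triangles having a vertex with $\Sigma(i)>\varsigma$ have total area $O(\varsigma)=o(1)$, and $|\R^2\setminus G(y)|=o(1)$. Hence all but a vanishing fraction of the boxes contain an atom with $|x_1|<\ell/4$, $|x_2|<d/8$ and $\Sigma(i)\le\varsigma$. We discard the other boxes.

In each remaining box we fix such an atom, and we call \emph{row} the set of the atoms visited from it. No early stop occurs, so the row crosses the box, and $\sum_{j\in\text{row}}\vartheta_j^2\le\varsigma$. The coordinate $x_2$ oscillates along the row by at most $\ep\sum_j\vartheta_j\le C\ep(\varsigma M/\delta)^{1/2}=o(d)$. Hence the polygonal line through the points $y_j+\frac h2\ep\nu$, with $j$ in the row, is a graph $x_2=g(x_1)$ with $|g|\le d/4$ and $|g'|\le C\sqrt\varsigma$.

\emph{Step 2: construction.} We set
\[
\Theta(t):=\min\{(t+\tfrac12)^+,1\},\qquad\rho(x_1):=\tfrac14\big(|x_1|-\tfrac\ell2+2d\big)^+,\qquad\chi(x_1):=\min\big\{1,(\tfrac\ell2-|x_1|)/d\big\},
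\]
and, in the box,
\[
U(x):=\ep\,\chi(x_1)\Big[\Theta\Big(\frac{x_2-g(x_1)}{\rho(x_1)}\Big)-\frac{x_2}d-\frac12\Big]b .
\]
Where $\rho=0$, the term $\Theta(\cdot)$ stands for the characteristic function of $\{x_2>g(x_1)\}$. The field $U$ vanishes on the boundary of the box, and we set $U:=0$ outside the chosen boxes.

We have $|U|\le\ep$. The field $U$ is continuous except on the \emph{cuts} $\{x_2=g(x_1),\ |x_1|\le\frac\ell2-2d\}$, across which it jumps by $\ep b$. We call \emph{tips} the endpoints of the cuts; they are the cores of the new dislocations. Outside the cuts,
\begin{equation}\label{gradU}
\nabla U=-\delta\gamma\,b\otimes\nu\ \text{ if }|x_1|<\tfrac\ell2-2d,\qquad|\nabla U|\le\frac{C\ep}{\dist(x,\text{tips})}\ \text{ in the rest of the box}.
\end{equation}
Let $\hat v:=v-\hat w+\hat w\circ(\mathrm{id}+\delta w)^{-1}$, so that $\hat v\to v$ in $C^1$. We define
\[
Z:=\delta\hat v+U,\qquad y'_i:=y_i+Z(y_i).
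\]
For small $\ep$ we have $y'\in\A_\ep(w')$. Moreover, $u^{y'}\to u+v=u'$ in $L^1$, since $\ep/\delta\to0$. Note also that
\begin{equation}\label{nofar}
|r'_{ij}-r_{ij}|\le C\delta r_{ij}+2\qquad\text{for all }i,j .
\end{equation}

\emph{Step 3: the new neighbors.} Let $K$ be a large constant. Let $X$ be the set of the atoms of $y$ that are irregular, or belong to a bond with $|r_{ij}-1|>\alpha/2$, or lie within $K\ep$ of a tip. By Lemma \ref{lem:energy}, and since $M\to\infty$, we have $\#X=o(\delta^2/\ep^2)$. Let $i\notin X$. By \eqref{nofar}, its neighbors in $y'$ come from $B_{4\ep}(y_i)$. We distinguish two cases.

(A) \emph{The atom $y_i$ is at distance greater than $4\ep$ from the cuts.} Set $\Lambda_i:=\ep/\dist(y_i,\text{tips})$ if this number exceeds $\delta$, and $\Lambda_i:=0$ otherwise. By \eqref{gradU}, on $B_{4\ep}(y_i)$ the field $Z$ has Lipschitz constant at most $C(\delta+\Lambda_i)\le C(\delta+1/K)$. If $K$ is large, (G2) shows that $i$ is uncrowded in $y'$ and has the same six neighbors, with $|r'_{ij}-r_{ij}|\le C(\delta+\Lambda_i)$.

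(B) \emph{The atom $y_i$ is within $4\ep$ of a cut.} Then it is within $5\ep$ of an atom $y_l$ of the row, to which we apply (G4). The atoms of $B_{15\ep}(y_l)$ above the cut are exactly those close to points $y_l+\ep\xi$ with $\xi\in\Tl$ and $\xi\cdot\nu>0$. In this ball, up to a constant and an error $O(\delta\ep)$, the field $Z$ equals $\ep b$ above the cut and $0$ below. Shifting the upper half of $\Tl$ by $b$ maps $\Tl$ onto itself. Hence, near $y'_i$, the configuration $y'$ is within $C(\vartheta_l+\delta)\ep$ of a perfect lattice. In particular, $i$ is uncrowded in $y'$ and has six neighbors.

In case (B), bonds are exchanged only between the row and the one above it. Each atom of the row loses one neighbor and gains one, in both cases with $|r'_{ij}-r_{ij}|=t_0+o(1)$. The other bonds satisfy $|r'_{ij}-r_{ij}|\le C(\vartheta_l+\delta)$.

Counting the boxes, we see that the errors in the two cases satisfy
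\begin{equation}\label{errors}
\ep^2\sum_{\text{case (A)}}\Lambda_i^2\le C\frac{\delta^2}M|\log\ep|=o(\delta^2),\qquad
\ep^2\sum_{l\in\text{rows}}(\vartheta_l+\delta)^2\le C\frac{\delta^2}M(\varsigma+\delta M)=o(\delta^2).
\end{equation}
By \eqref{nofar} and Lemma \ref{lem:energy}(i), there are $o(\delta^2/\ep^2)$ bonds of $y$ or of $y'$ with an endpoint in $X$. Every close pair of $y'$ is such a bond, and every irregular atom of $y'$ is in $X$ or is a neighbor of an atom of $X$. Hence $N(y')=o(\delta^2/\ep^2)$.

\emph{Step 4: the dissipation.} The bonds with an endpoint in $X$ contribute $o(\delta^2)$ to $\D(y,y')$. By \eqref{psi} and \eqref{errors}, the bonds that are not exchanged contribute $O(\delta^2)$. In each box, the exchanged bonds contribute at most $(1+o(1))\ep\ell=(1+o(1))\delta\gamma\,\ell d$. Summing over the boxes and the squares, we get
\[
\limsup_{\ep\to0}\D(y,y')/\delta\le\sum_\Pi\gamma|\Pi|=\HH(q).
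\]

\emph{Step 5: the energy.} By Lemma \ref{lem:energy}(iii), it remains to show that $e^{y'}\to e'=e+Ev-q$ in $L^2$. The triangles of $y'$ with a vertex in $X$ contribute at most $C\ep^2\#X/\delta^2=o(1)$ to $\int|e^{y'}|^2$. By \eqref{errors}, those with a vertex in case (B) also contribute $o(1)$.

Any other triangle $T'$ of $y'$ is the image of a triangle $T$ of $y$ under an affine map with gradient $\Id+L_T$. Here $|L_T|\le C(\delta+\Lambda_i)$ for a vertex $i$ of $T$, and
\[
\Id+2\delta e_{T'}=(\Id+L_T)(\Id+2\delta e_T)(\Id+L_T)^{\mathrm T}.
\]
In particular, $|e_{T'}|\le C(|e_T|+1+\Lambda_i/\delta)$. By \eqref{errors} and the equi-integrability of $|e^y|^2$, any family of such triangles with vanishing area contributes $o(1)$.

Up to such a family, $T$ lies either outside all the squares, or in the part $|x_1|<\frac\ell2-2d$ of a chosen box. By \eqref{gradU}, we then have $|L_T|\le C\delta$ and
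\[
|e_{T'}-e_T-Ev+q|\le o(1)(1+|e_T|)\quad\text{on }T,
\]
uniformly in $T$. These triangles cover the plane up to a set of vanishing area. Each of them is moved by $O(\delta)$, and $|T'|=(1+o(1))|T|$. Since $e^y+Ev-q\to e'$ in $L^2$, we conclude by approximating $e'$ in $L^2$ with continuous functions.
\end{proof}

The next result shows that $\delta$ cannot be too large. It is an atomistic version of the rank-one connection between a crystal and its sheared and rotated copy used in \cite{CT}.

\begin{proposition}\label{prop:kink}
Assume that $\sqrt\ep\ll\delta\ll1$, and let $y_i:=i$. Then there exist $(u',e',p')\in\A(0)$ and $y'_\ep\in\A_\ep(0)$ such that $y'_\ep\to(u',e')$ strongly and
\[
\lim_{\ep\to0}\D(y,y'_\ep)/\delta<\HH(p').
\]
\end{proposition}

\begin{proof}
Let $\gamma:=1/(2h)$ and $F:=\Id+\gamma s_3\otimes m_3$. The map $\Psi(i):=i+\ep\lfloor i\cdot m_3/(2h\ep)\rfloor s_3$ is a bijection of $\ep\Tl$. It performs a unit slip on every second row, and $|\Psi(i)-Fi|\le\ep$.

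The unit vector $b$ parallel to $(-\gamma,2)$ satisfies $|Fb|=1$. Let $R$ be the rotation with $RFb=b$. Then $RF=\Id+\gamma\,b\otimes\nu$ for a unit vector $\nu$ orthogonal to $b$. The vector $b$ is neither parallel nor orthogonal to any $s_k$. So $b\odot\nu$ lies on the circle through the vertices of $\{H\le1\}$ and is not a vertex, whence $H(b\odot\nu)>1$.

We use coordinates $x_1,x_2$ along $b,\nu$, and we may assume that $[-\rho,\rho]^2\subset\Omega$ for some $\rho>0$. Let $\tau\in C_c^\infty(-\rho,\rho)$ be nonnegative and positive exactly on an interval. Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[\rho,\infty)$. We consider the band $\Xi:=\{0<x_2<\delta\tau(x_1)\}$ and the field
\[
Z(x):=\gamma\big(\min\{x_2^+,\delta\tau(x_1)\}-\delta\tau(x_1)\zeta(x_2)\big)b .
\]
We set $y'_i:=i+Z(i)$ for $i\notin\Xi$, and $y'_i:=i+Z(i)+R(\Psi(i)-Fi)$ for $i\in\Xi$. The map $\mathrm{id}+Z$ is uniformly bi-Lipschitz, and in $\Xi$ it equals $RFx-\gamma\delta\tau\zeta b$.

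Therefore every atom whose label is at distance greater than $C\ep$ from $\partial\Xi$ is surrounded in $y'$ by a perfect lattice, strained by $O(\delta)$. The other $O(1/\ep)$ atoms contribute $O(\ep)=o(\delta^2)$ to the energy and to the dissipation. It follows that $y'\to(u',e')$ strongly, where
\[
u'=\gamma\tau(x_1)\big(\chi_{\{x_2>0\}}-\zeta(x_2)\big)b
\]
and $e'$ is the absolutely continuous part of $Eu'$. Hence $\HH(p')=\gamma H(b\odot\nu)\int\tau$. On the other hand, in the band there are one lost bond and one gained bond for every two atoms. Thus $\D(y,y')=(1+o(1))|\Xi|/(2h)=(1+o(1))\delta\gamma\int\tau$.
\end{proof}

\section{The quasistatic evolution}

In this section we iterate the incremental problem and let the time step vanish.

\subsection{Description of the problem}
We assume \eqref{regime}, and that $\Omega$ is connected and of class $C^2$. Let $t\mapsto w(t)$ be absolutely continuous from $[0,\bar t\,]$ to $H^1(\R^2;\R^2)$, with $w(0)=0$ and $w(t)\in C^2_c(B;\R^2)$ for every $t$. Fix $\kappa>0$ and a time step $\tau>0$. We set $y^0_i:=i$ and, for $1\le n\le\bar t/\tau$, we choose
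\begin{equation}\label{scheme}
y^n_\ep\in\operatorname{argmin}\big\{\E(y)+\kappa\delta\,\D(y^{n-1}_\ep,y):\ y\in\A_\ep(w(n\tau))\big\}.
\end{equation}
Minimizers exist, because $\A_\ep(w(n\tau))$ is compact, $\E$ is continuous, and $\D$ is lower semicontinuous. The corresponding continuum scheme starts from $(u^0,e^0,p^0)=0$ and reads
\begin{equation}\label{limscheme}
(u^n,e^n,p^n)\in\operatorname{argmin}\big\{\Q(e)+\kappa\HH(p-p^{n-1}):\ (u,e,p)\in\A(w(n\tau))\big\}.
\end{equation}
We write $y_{\ep,\tau}(t):=y_\ep^{\lfloor t/\tau\rfloor}$, and we define $(u_\tau,e_\tau,p_\tau)(t)$ in the same way.

A \emph{quasistatic evolution} is a map $t\mapsto(u(t),e(t),p(t))\in\A(w(t))$ such that, for every $t$,
\begin{gather*}
\Q(e(t))\le\Q(\tilde e)+\kappa\HH(\tilde p-p(t))\qquad\text{for all }(\tilde u,\tilde e,\tilde p)\in\A(w(t)),\\
\Q(e(t))+\kappa\operatorname{Var}_\HH(p;0,t)=\Q(e(0))+\int_0^t\!\!\int_{\R^2}\C e(s):E\dot w(s)\ud x\ud s,
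\end{gather*}
where $\operatorname{Var}_\HH$ is the total variation in time with respect to $\HH$. The function $\kappa H$ is the support function of the hexagon $\{\sigma\in\mathbb M_D:|s_k\cdot\sigma m_k|\le\kappa\text{ for all }k\}$. Hence this is the weak form of the system
\[
\sigma=\C e,\qquad\operatorname{div}\sigma=0,\qquad|s_k\cdot\sigma m_k|\le\kappa,\qquad\dot p=\sum_k\dot\gamma_k\,s_k\odot m_k,\qquad\dot\gamma_k\,s_k\cdot\sigma m_k=\kappa|\dot\gamma_k|
\]
in $\Omega$.

We use the following result of Dal Maso, DeSimone and Mora \cite[Theorems 4.5, 4.8 and 5.9]{DDM}, with Dirichlet conditions on all of $\partial\Omega$ and no applied forces. Every sequence $\tau\to0$ has a subsequence along which, for every $t$, $u_\tau(t)\to u(t)$ weakly$^*$ in $BD$, $p_\tau(t)\to p(t)$ weakly$^*$ as measures, and $e_\tau(t)\to e(t)$ in $L^2$. The limit is a quasistatic evolution starting from $0$. All such evolutions have the same stress $\sigma(t)=\C e(t)$.

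\subsection{The main result for the evolution}

\begin{theorem}\label{teo:evol}
Let $y^n_\ep$ be any solutions of \eqref{scheme}.
\begin{itemize}
\item[(i)] For fixed $\tau$, every sequence $\ep\to0$ has a subsequence along which, for every $n\ge1$,
\[
y^n_\ep\to(u^n,e^n)\text{ strongly},\qquad\D(y_\ep^{n-1},y_\ep^n)/\delta\to\HH(p^n-p^{n-1}),
\]
where the triples $(u^n,e^n,p^n)$ solve \eqref{limscheme}. As $\tau\to0$ along a subsequence, their interpolations converge to a quasistatic evolution.
\item[(ii)] The atomistic stresses converge without passing to subsequences: for every $t\in[0,\bar t\,]$,
\[
\lim_{\tau\to0}\,\lim_{\ep\to0}\big\|\C e^{y_{\ep,\tau}(t)}-\sigma(t)\big\|_{L^2(\Omega)}=0 .
\]
\end{itemize}
\end{theorem}

\begin{proof}
We argue by induction on $n$, starting from the strong convergence $y^0\to(0,0)$. Assume that $y^{n-1}_\ep\to(u^{n-1},e^{n-1})$ strongly. We compare $y_\ep^n$ with the recovery sequences given by Theorem \ref{teo:gamma}(ii). For every $(u,e,p)\in\A(w(n\tau))$ we obtain
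\begin{equation}\label{upper}
\limsup_{\ep\to0}\Big(\frac{\E(y^n_\ep)}{\delta^2}+\kappa\frac{\D(y_\ep^{n-1},y^n_\ep)}\delta\Big)\le\Q(e)+\kappa\HH(p-p^{n-1}).
\end{equation}
By Theorem \ref{teo:comp}, along a subsequence $y_\ep^n\to(u^n,e^n)$ with $(u^n,e^n,p^n)\in\A(w(n\tau))$. By Theorem \ref{teo:gamma}(i) and \eqref{upper}, this triple solves \eqref{limscheme}. Choosing it as the competitor in \eqref{upper}, we see that the energy and the dissipation converge separately. In particular the convergence is strong, and the induction step is complete. The last claim in (i) is the result of \cite{DDM} recalled above.

In the variables $(u-u^{n-1},e)$, problem \eqref{limscheme} depends on the previous step only through $e^{n-1}$. It is convex, and strictly convex in $e$. By induction, $e^n$ is uniquely determined. Hence, by Lemma \ref{lem:energy}(iii), $e^{y_\ep^n}\to e^n$ in $L^2$ along the whole family. Since $\sigma(t)$ is unique, also $\C e_\tau(t)\to\sigma(t)$ in $L^2$ along the whole family $\tau\to0$. This proves (ii).
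\end{proof}

\begin{thebibliography}{99}
\bibitem{ADGP} Alicandro, R., De Luca, L., Garroni, A., Ponsiglione, M.: Metastability and dynamics of discrete topological singularities in two dimensions: a $\Gamma$-convergence approach. {\it Arch. Rational Mech. Anal.} {\bf 214} (2014), 269--330.

\bibitem{ADLPP} Alicandro, R., De Luca, L., Lazzaroni, G., Palombaro, M., Ponsiglione, M.: Coarse-graining of a discrete model for edge dislocations in the regular triangular lattice. {\it J. Nonlinear Sci.} {\bf 33} (2023), art. n. 33.

\bibitem{ADPP} Alicandro, R., De Luca, L., Palombaro, M., Ponsiglione, M.: $\Gamma$-convergence analysis of the nonlinear self-energy induced by edge dislocations in semi-discrete and discrete models in two dimensions. arXiv:2305.02130.

\bibitem{BRT} Bonicatto, P., Rindler, F., Turnbull, H.: Homogenisation of elasto-plastic evolutions driven by the flow of dislocations. arXiv:2410.02906.

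\bibitem{BSV} Braides, A., Solci, M., Vitali, E.: A derivation of linear elastic energies from pair-interaction atomistic systems. {\it Netw. Heterog. Media} {\bf 2} (2007), 551--567.

\bibitem{CGO} Conti, S., Garroni, A., Ortiz, M.: A discrete crystal model in three dimensions: the line-tension limit for dislocations. arXiv:2407.15400.

\bibitem{CT} Conti, S., Theil, F.: Single-slip elastoplastic microstructures. {\it Arch. Rational Mech. Anal.} {\bf 178} (2005), 125--148.

\bibitem{DDM} Dal Maso, G., DeSimone, A., Mora, M.G.: Quasistatic evolution problems for linearly elastic--perfectly plastic materials. {\it Arch. Rational Mech. Anal.} {\bf 180} (2006), 237--291.

\bibitem{EIM} El Hajj, A., Ibrahim, H., Monneau, R.: Dislocation dynamics: from microscopic models to macroscopic crystal plasticity. arXiv:0903.1438.

\bibitem{FL} Falk, M.L., Langer, J.S.: Dynamics of viscoplastic deformation in amorphous solids. {\it Phys. Rev. E} {\bf 57} (1998), 7192--7205.

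\bibitem{FGS} Fortuna, M., Garroni, A., Spadaro, E.: On the Read--Shockley energy for grain boundaries in poly-crystals. arXiv:2306.07742.

\bibitem{FKS} Friedrich, M., Kreutz, L., Schmidt, B.: Emergence of rigid polycrystals from atomistic systems with Heitmann--Radin sticky disk energy. arXiv:2006.01558.

\bibitem{GLP} Garroni, A., Leoni, G., Ponsiglione, M.: Gradient theory for plasticity via homogenization of discrete dislocations. {\it J. Eur. Math. Soc.} {\bf 12} (2010), 1231--1266.

\bibitem{Gi} Ginster, J.: Plasticity as the $\Gamma$-limit of a two-dimensional dislocation energy: the critical regime without the assumption of well-separateness. arXiv:1805.12195.

\bibitem{LL} Lauteri, G., Luckhaus, S.: An energy estimate for dislocation configurations and the emergence of Cosserat-type structures in metal plasticity. arXiv:1608.06155.

\bibitem{LM} Luckhaus, S., Mugnai, L.: On a mesoscopic many-body Hamiltonian describing elastic shears and dislocations. {\it Contin. Mech. Thermodyn.} {\bf 22} (2010), 251--290.

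\bibitem{MT} Mielke, A., Truskinovsky, L.: From discrete visco-elasticity to continuum rate-independent plasticity: rigorous results. {\it Arch. Rational Mech. Anal.} {\bf 203} (2012), 577--619.

\bibitem{MPS} Mora, M.G., Peletier, M.A., Scardia, L.: Convergence of interaction-driven evolutions of dislocations with Wasserstein dissipation and slip-plane confinement. {\it SIAM J. Math. Anal.} {\bf 49} (2017), 4149--4205.

\bibitem{MSZ} M\"uller, S., Scardia, L., Zeppieri, C.I.: Geometric rigidity for incompatible fields, and an application to strain-gradient plasticity. {\it Indiana Univ. Math. J.} {\bf 63} (2014), 1365--1396.

\bibitem{RSC} Reina, C., Schl\"omerkemper, A., Conti, S.: Derivation of $\mathrm{F=F^eF^p}$ as the continuum limit of crystalline slip. {\it J. Mech. Phys. Solids} {\bf 89} (2016), 231--254.

\bibitem{SS} Sandier, E., Serfaty, S.: {\it Vortices in the Magnetic Ginzburg--Landau Model}. Birkh\"auser, Boston, 2007.

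\bibitem{SZ} Scardia, L., Zeppieri, C.I.: Line-tension model for plasticity as the $\Gamma$-limit of a nonlinear dislocation energy. {\it SIAM J. Math. Anal.} {\bf 44} (2012), 2372--2400.

\bibitem{Te} Temam, R.: {\it Mathematical Problems in Plasticity}. Gauthier-Villars, Paris, 1985.

\bibitem{Th} Theil, F.: A proof of crystallization in two dimensions. {\it Comm. Math. Phys.} {\bf 262} (2006), 209--236.
\end{thebibliography}
\end{document}
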